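\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{The $\nu^{1/3}$ Transition Threshold at Low Regularity\\ for the Poiseuille Flow in a Periodic Strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the 2D Navier--Stokes equations near the Poiseuille flow $(y^2,0)$ on $\TT\times\RR$. We prove that vorticity perturbations of size $\nu^{1/3}$ in a weighted $H^s$ space, $s>4/3$, undergo enhanced dissipation at rate $\nu^{1/2}$. The best exponent previously published for this domain is $5/8$. The decay persists when an arbitrary $L^2$ perturbation of size $\nu^{1/2}$ is added, which gives the exponent $(\frac12-\frac s8)+$ for $0<s\le4/3$. The $\nu^{1/3}$ statement is false for $s<1/2$. The proof compares the level sets of the total vorticity with those of an approximate solution by means of a relative entropy.
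\end{abstract}

\section{Introduction}
Consider the incompressible Navier--Stokes equations
\[
\de_tU+U\cdot\nabla U+\nabla P=\nu\Delta U,\qquad \nabla\cdot U=0,
\]
on $\TT\times\RR$, with $\TT=\RR/2\pi\ZZ$ and $0<\nu<1$. The vorticity $\Omega=\nabla^\perp\cdot U$, where $\nabla^\perp=(-\de_y,\de_x)$, is transported and diffused. The Poiseuille flow $(y^2,0)$ is a steady state with vorticity $-2y$. Writing $U=(y^2,0)+u$ and $\Omega=-2y+\omega$, we obtain
\begin{equation}\label{NS}
\de_t\omega+y^2\de_x\omega-2\de_x\psi+u\cdot\nabla\omega=\nu\Delta\omega,\qquad
\Delta\psi=\omega,\quad u=\nabla^\perp\psi,\quad \omega(0)=\omega_{in}.
\end{equation}
Let $\PP_0$ be the average in $x$ and $\PP_{\neq}=1-\PP_0$. The vorticity determines $\PP_0u_1$ up to a function of time, which only translates the solution in $x$. We fix it by $\PP_0u_1(t,0)=0$.

We always assume $\jb y\omega_{in}\in L^2$, but this norm enters none of our bounds. In this class, standard weighted energy estimates give a unique global solution, depending continuously on the datum. By density we may therefore work with Schwartz data, whose solutions are smooth and decay rapidly in $y$.

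\subsection{Estimates for the linearized flow}
On nonzero modes, the linearized Euler equation is $\de_t\varphi+\de_x\cR\varphi=0$, where
\[
\cR=y^2-2\Delta^{-1}.
\]
The vector field $Z=\de_y+2ty\de_x$ commutes with $\de_t+y^2\de_x$, but not with the nonlocal term. It can nevertheless be controlled.

\begin{theorem}\label{thm lin}
If $\PP_0f=0$ and $\varphi=e^{-t\de_x\cR}f$, then for all $t\ge0$
\[
\norm{Z^2\varphi}_{L^2}+t^2\norm{\de_x^2\Delta^{-1}\varphi}_{L^2}\le C\norm f_{H^2}.
\]
\end{theorem}

In a channel, $t^{-2}$ damping near the Poiseuille flow is due to Wei, Zhang and Zhao \cite{WZZ}. Our proof uses the fact, exploited by N.~Zhang \cite{Zh}, that in Fourier variables $\cR$ is a Schr\"odinger operator with a repulsive potential. We apply to it the pseudo-conformal operator of Cuccagna, Georgiev and Visciglia \cite{CGV}. A related second order operator is used for the Kolmogorov flow in \cite{CJWZ}.

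\subsection{Nonlinear enhanced dissipation and transition threshold}
The transition threshold problem asks for the smallest $\gamma$ such that perturbations of size $\nu^\gamma$ still lose their $x$-dependence on the linear time scale $\nu^{-1/2}$. On $\TT\times\RR$, Coti Zelati, Elgindi and Widmayer \cite{CZEW} obtained $\gamma=\frac34+$. Del Zotto \cite{DZ} reached $\frac23$ in $L^2$ up to a logarithm, and Liang, Zhai and Zhai \cite{LZZ} removed the logarithm in a weighted Sobolev space. N.~Zhang \cite{Zh} proved $\gamma=\frac58$ in $H^1_xL^2_y$, also allowing a smooth change of the shear independent of $\nu$, and suggested that $\frac13$ might be attainable.

The exponent $\frac13$ is known for the Couette flow \cite{MZ,WZ} and, for $H^3$ data, for the Kolmogorov flow \cite{CJWZ}. For the Poiseuille flow in a bounded channel with Navier-slip walls, the exponents $\frac23$ \cite{DL} and $\frac58$ \cite{Ch} were followed by the result closest to ours. Li, Luo and Yang \cite{LLY} reach $\frac13$ for $H^3$ data, and bound the decaying part by its initial $H^3$ norm.

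We reach $\frac13$ on the strip, with little more than $4/3$ derivatives and with the same $L^2$ estimate as in \cite{DZ}.

\begin{theorem}\label{thm main}
Let $s>4/3$ and $\beta>1/3$. There are $\eps_0,C_1,c_1>0$ such that, if $0<\nu<1$ and
\[
\norm{\jb y^\beta\omega_{in}}_{H^s}\le\eps_0\nu^{1/3},
\]
then the solution of \eqref{NS} satisfies, for all $t\ge0$,
\begin{equation}\label{main}
\norm{\PP_{\neq}\omega(t)}_{L^2}\le C_1e^{-c_1\nu^{1/2}t}\norm{\PP_{\neq}\omega_{in}}_{L^2}.
\end{equation}
\end{theorem}

This is the case $g=0$ of the next result, in which part of the datum has no regularity.

\begin{theorem}\label{thm sum}
Let $s>4/3$ and $\beta>1/3$. There are $\eps_0,C_1,c_1>0$ such that, if $0<\nu<1$ and
\[
\omega_{in}=f+g,\qquad \norm{\jb y^\beta f}_{H^s}\le\eps_0\nu^{1/3},\qquad \norm g_{L^2}\le\eps_0\nu^{1/2},
\]
then, for all $t\ge0$,
\[
\norm{\PP_{\neq}\omega(t)}_{L^2}\le C_1e^{-c_1\nu^{1/2}t}\big(\norm{\PP_{\neq}\omega_{in}}_{L^2}+\norm{\PP_0g}_{L^2}\big).
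\]
\end{theorem}

In particular, any positive amount of regularity brings the exponent below $\frac12$.

\begin{cor}\label{cor}
Let $0<s\le4/3$, $\beta>1/3$ and $\gamma>\frac12-\frac s8$. There are $\eps_0,C_1,c_1>0$ such that $\norm{\jb y^\beta\omega_{in}}_{H^s}\le\eps_0\nu^\gamma$ implies $\norm{\PP_{\neq}\omega(t)}_{L^2}\le C_1e^{-c_1\nu^{1/2}t}\norm{\omega_{in}}_{L^2}$ for all $t\ge0$.
\end{cor}

Some regularity is necessary in Theorem \ref{thm main}. The obstruction is a thin shear layer, as for the Couette flow in \cite{LMZ}.

\begin{prop}\label{prop low}
Let $s,\beta\ge0$ and $C_1>0$. There are $K>0$ and, along a sequence $\nu\to0$, data with $\norm{\jb y^\beta\omega_{in}}_{H^s}\le K\nu^{\frac12-\frac s3}$ and $\sup_t\norm{\PP_{\neq}\omega(t)}_{L^2}>C_1\norm{\PP_{\neq}\omega_{in}}_{L^2}$. Hence Theorem \ref{thm main} is false for $s<1/2$.
\end{prop}

We do not determine the threshold for every $s$. In particular, we do not know whether \eqref{main} holds at size $\nu^{1/3}$ for $1/2\le s\le4/3$ or without the weight. Nor do we prove that $\frac13$ is optimal for smooth data.

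The main difficulty is the transport of the regular part of the solution by the velocity of the rough part. We remove this term using the Rayleigh condition. As long as an approximate total vorticity is monotone in $y$, the vertical displacement between its level sets and those of $\Omega$ obeys an exact identity from which the term is absent. For shear flows, the functional involved is the finite-amplitude pseudomomentum \cite{MS}, which goes back to Arnold's method. Similar uses of the Rayleigh condition appear for the hydrostatic Euler equations in \cite{Br,MW}. Once the regular part has decayed, we conclude with a virial estimate for the same displacement.

Heuristically, a wave with $x$-frequency $k$ at height $y$ reaches the $y$-frequency $(|ky|/\nu)^{1/3}$ before it is dissipated. Monotonicity thus costs a factor $|ky|^{1/3}$ on top of an $L^\infty$ bound, which explains the conditions on $s$ and $\beta$.

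\paragraph{Structure of the paper}
Section 2 contains the linear estimates, and Section 3 uses them to build an approximate solution. The relative entropy is introduced in Section 4, and the decay near a shear flow is proved in Section 5. Section 6 completes the proofs of the nonlinear results.

\paragraph{Notation}
We write $\norm\cdot$ and $\jb{\cdot,\cdot}$ for the $L^2$ norm and product, $\norm\cdot_p$ for the $L^p$ norm, and $\jb y=(1+y^2)^{1/2}$. Implicit constants in $\lesssim$ depend only on $s$ and $\beta$. Integrals without limits are over the spatial domain. We fix a smooth radial symbol $0\le\kappa\le1$, equal to $1$ for $|(k,\eta)|\le1$ and to $0$ for $|(k,\eta)|\ge2$. We denote by $\kappa$ also the corresponding Fourier multiplier, and by $\kappa_\Lambda$ the one with symbol $\kappa(\cdot/\Lambda)$.

\section{Pseudo-conformal Estimates}
By scaling it is enough to treat the first Fourier mode in $x$. In this section, functions depend only on $y$, and
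\[
\Delta_1=\de_y^2-1,\qquad \cH=y^2-2\Delta_1^{-1},\qquad Z=\de_y+2ity.
\]
In the Fourier variable, $\cH=-\de_\eta^2+V$ with $V=2\jb\eta^{-2}$. Thus $\cH$ is self-adjoint and positive, and $e^{-it\cH}$, $e^{-\tau\cH}$ preserve the Schwartz class.

\begin{prop}\label{prop lin}
Let $F$ be Schwartz, $t\in\RR$, $\tau\ge0$, $\varphi=e^{-it\cH}e^{-\tau\cH}F$ and $\Psi=\Delta_1^{-1}\varphi$. For $0\le\alpha\le2$ and $0<\beta<1$,
\begin{gather}
\norm{Z^2\varphi}+\jb t\norm{Z\Psi}+\jb t^2\norm\Psi\lesssim\log(2+\tau)\norm F_{H^2},\label{l1}\\
\norm{Z\varphi}+\norm\varphi_\infty\lesssim\norm F_{H^1},\label{l2}\\
\norm\varphi\lesssim\jb\tau^{-\alpha/2}\norm F_{H^\alpha},\qquad \tau^{1/2}\norm{y\varphi}+\tau\norm{y^2\varphi}\lesssim\norm F,\label{l3}\\
\norm{y\varphi}_\infty\lesssim\rho(\tau)\norm{\jb y^\beta F}_{H^1},\qquad \rho(\tau)=\min\{\tau^{-(1-\beta)/2},\tau^{-1/2}\}.\label{l4}
\end{gather}
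\end{prop}

Theorem \ref{thm lin} follows at once. Indeed, if $f=\sum_{k\ne0}f_k(y)e^{ikx}$ and $f_k(y)=F_k(|k|y)$, then
\begin{equation}\label{scale}
\big(e^{-t\de_x\cR+\tau\de_x^2\cR}f\big)_k(y)=\big(e^{-i(t/k)\cH}e^{-\tau\cH}F_k\big)(|k|y),\quad
\norm{F_k}_{H^\alpha}=|k|^{\frac12-\alpha}\norm{(k^2-\de_y^2)^{\frac\alpha2}f_k}.
\end{equation}
On the mode $k$, the field $\de_y+2ty\de_x$ becomes $|k|$ times the present $Z$ at time $t/k$. It remains to apply \eqref{l1} with $\tau=0$ and sum in $k$.

We prove the proposition after a lemma. A stronger form of \eqref{kato}, with viscosity, is in \cite{Zh}.

\begin{lemma}
For Schwartz functions $\varphi$, $F$ and $\Psi=\Delta_1^{-1}\varphi$,
\begin{gather}
\norm\Psi^2+\norm{y\Psi}^2\le\norm{\cH\varphi}\norm\Psi,\qquad \norm{y^2\varphi}\le3\norm{\cH\varphi},\qquad \norm{y^2\varphi}_\infty\le2\norm{\cH\varphi}_\infty,\label{rellich}\\
\int_\RR\norm{\Delta_1^{-1}e^{-it\cH}F}^2dt\lesssim\norm F^2.\label{kato}
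\end{gather}
\end{lemma}

\begin{proof}
Since $\cH\varphi=y^2(\Psi''-\Psi)-2\Psi$, we have
\[
-\operatorname{Re}\jb{\cH\varphi,\Psi}=\norm{y\Psi'}^2+\norm{y\Psi}^2+\norm\Psi^2 .
\]
Evaluating $\cH\varphi$ at a maximum point of $|\Psi|$ gives $2\norm\Psi_\infty\le\norm{\cH\varphi}_\infty$. As $y^2\varphi=\cH\varphi+2\Psi$, this proves \eqref{rellich}.

Let $q(t,\eta)$ be the Fourier transform of $e^{-it\cH}F$, so that $i\de_tq=-q''+Vq$. The Morawetz identity with $m=\eta/\jb\eta$ reads
\begin{align*}
\frac d{dt}\operatorname{Im}\int m\bar qq'&=\int2m'|q'|^2-\big(\tfrac12m'''+mV'\big)|q|^2\\
&=\int\frac{2|q'|^2}{\jb\eta^3}+\frac{\frac32-2\eta^2+4\eta^4}{\jb\eta^7}|q|^2 .
\end{align*}
Hence
\[
\iint\jb\eta^{-3}(|q'|^2+|q|^2)\,d\eta\,dt\lesssim\norm F\norm{\cH^{1/2}F},
\]
and this extends by density to the form domain of $\cH$. It gives \eqref{kato} if $F$ has spectral support in $[0,1]$.

If the spectral support lies in $[E,2E]$ with $E\ge1$, then by Plancherel's theorem in time
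\[
E\iint\frac{|q|^2}{\jb\eta^4}\le\operatorname{Re}\iint\frac{(i\de_tq)\bar q}{\jb\eta^4}
=\operatorname{Re}\iint\frac{(-q''+Vq)\bar q}{\jb\eta^4}\lesssim E^{1/2}\norm F^2 .
\]
Pieces with disjoint spectral supports have disjoint time frequencies, so they are orthogonal in $L^2_t$. Summing them gives \eqref{kato}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop lin}]
\emph{The case $\tau=0$.} Let $P(t)=-Z^2-8t^2\Delta_1^{-1}$. For $t\ne0$ the unitary operator $\mathcal M=e^{\de_y^2/(4it)}$ commutes with $\Delta_1$, and
\[
Z=2it\,\mathcal My\mathcal M^{-1},\qquad P=4t^2\mathcal M\cH\mathcal M^{-1}.
\]
Applying \eqref{rellich} to $\mathcal M^{-1}\varphi$, we get
\begin{equation}\label{P}
4t^2\norm\Psi^2+\norm{Z\Psi}^2\le\norm{P\varphi}\norm\Psi,\qquad \norm{Z^2\varphi}\le3\norm{P\varphi}.
\end{equation}
Since $Z$ commutes with $\de_t+iy^2$, the commutator $[\de_t+i\cH,P]$ is the Fourier multiplier $4t(2V+\eta V')=16t\jb\eta^{-4}$. Thus
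\[
(\de_t+i\cH)P\varphi=16t\,\Delta_1^{-1}\Psi .
\]
For $0\le t\le T_0$ this gives $\norm{P\varphi}\le\norm{F''}+8T_0^2\norm F$. For $t\ge T_0$, the dual of \eqref{kato} and \eqref{P} give
\begin{align*}
\norm{P\varphi(t)}&\le\norm{P\varphi(T_0)}+C\Big(\int_{T_0}^tt'^2\norm\Psi^2dt'\Big)^{1/2}\\
&\le\norm{P\varphi(T_0)}+CT_0^{-1/2}\sup_{[T_0,t]}\norm{P\varphi}.
\end{align*}
Taking $T_0$ large, we find $\norm{P\varphi}\lesssim\norm F_{H^2}$. Negative times follow by complex conjugation. With \eqref{P} and $\norm\Psi\le\norm F$, this proves \eqref{l1}.

Interpolation with $\norm\varphi=\norm F$ gives $\norm{Z\varphi}\le\norm{P^{1/2}\varphi}\lesssim\norm F_{H^1}$. Since $Z=e^{-ity^2}\de_ye^{ity^2}$, we also have $\norm\varphi_\infty^2\le2\norm\varphi\norm{Z\varphi}$. This proves \eqref{l2}.

\emph{The case $\tau>0$.} The second bound in \eqref{l3} follows from $y^2\le\cH$, \eqref{rellich} and the spectral theorem. By \eqref{rellich} we also have $\norm{\Delta_1^{-1}e^{-\tau\cH}}_{L^2\to L^2}\le\tau^{-1}$. Duality and interpolation then give the first bound.

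The form of $\cH$ on $H^1$ is
\[
\jb{\cH F,-\Delta_1F}=\norm{yF'}^2+\norm{yF}^2+2\norm F^2+2\int yF\bar F'.
\]
Its real part is $\norm{yF'}^2+\norm{yF}^2+\norm F^2$, which dominates the modulus of its imaginary part. So $e^{-\tau\cH}$ is a bounded analytic semigroup on $H^1$:
\begin{equation}\label{analytic}
\norm{e^{-\tau\cH}F}_{H^1}+\tau\norm{\cH e^{-\tau\cH}F}_{H^1}\lesssim\norm F_{H^1}.
\end{equation}
Moreover, $\operatorname{Re}\jb{\Delta_1\cH F,\Delta_1F}\ge-4\norm{F'}^2\ge-4\norm{\Delta_1F}\norm F$. Therefore
\[
\frac d{d\tau}\norm{\Delta_1e^{-\tau\cH}F}\le4\norm{e^{-\tau\cH}F}\lesssim\jb\tau^{-1}\norm F_{H^2}.
\]
Applying the case $\tau=0$ to $e^{-\tau\cH}F$ now gives \eqref{l1} and \eqref{l2}.

Finally, suppose that $F$ is supported in $|y|\le2^{j+1}$ with $j\ge0$. Then $\norm{\cH F}_{H^1}\lesssim4^j\norm F_{H^1}$. By \eqref{rellich}, \eqref{l2} and \eqref{analytic},
\[
\norm{y\varphi}_\infty^2\le2\norm\varphi_\infty\norm{\cH\varphi}_\infty\lesssim\min\{4^j,\tau^{-1}\}\norm F_{H^1}^2 .
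\]
A smooth dyadic partition of unity in $y$ and the bound $\sum_{j\ge0}2^{-j\beta}\min\{2^j,\tau^{-1/2}\}\lesssim\rho(\tau)$ give \eqref{l4}.
\end{proof}

\section{Estimates for the Approximate Solution}
Lowering $s$ and $\beta$ only enlarges the class of data, so we may assume $4/3<1+\beta<s\le2$. For $0<\eps\le1$ set
\[
h=\nu^{1/3},\quad \Lambda=h^{-3/8},\quad T=h^{-5/4},\quad L=\log(2/h),\quad a=\eps h,\quad D=\eps h^{3/4}.
\]
Let $f$ be Schwartz with $\norm{\jb y^\beta f}_{H^s}\le a$, and let $f^\flat=\kappa_\Lambda f$. Since $s>4/3$,
\begin{equation}\label{cut}
\norm{\jb y^\beta f^\flat}_{H^s}\lesssim a,\qquad \norm{f-f^\flat}\lesssim\eps\nu^{1/2},\qquad L^2\norm{f^\flat}_{H^2}\lesssim D .
\end{equation}
With $\tau=\frac43\nu t^3$, define
\begin{gather*}
\theta^\flat=e^{\nu t\de_y^2}\PP_0f^\flat,\qquad \Phi(t,y)=-\int_0^t\!\!\int_0^y\theta^\flat\,dy'dt',\\
\varphi=e^{-t\de_x\cR+\tau\de_x^2\cR}\PP_{\neq}f^\flat,\qquad \chi=\Delta^{-1}\varphi .
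\end{gather*}
For a function $G$ write $G^\sharp(t,x,y)=G(t,x-\Phi(t,y),y)$. Our approximate solution is
\[
\omega_a=\theta^\flat+\varphi^\sharp .
\]
A damped Euler solution with this phase correction is also used in \cite{LLY}, following Wei and Zhang. Here the damping factor is a function of $\cR$ rather than of $y$, so that it commutes with the linear flow.

Let $u_a$ be the velocity of $\omega_a$, normalized like $u$. Put $N=\norm{|\de_x|^{4/3}\omega_a}$ and
\begin{align}
r&=\de_t\omega_a+y^2\de_x\omega_a-2u_{a,2}+u_a\cdot\nabla\omega_a-\nu\Delta\omega_a,\label{res}\\
\Gamma&=\nu+\norm{y\de_x\omega_a}_\infty+N+N^2+\norm{\omega_a}_\infty^2+\norm{\de_x\omega_a}_\infty^2 .\label{Gamma}
\end{align}

\begin{prop}\label{prop app}
We have $\norm{\nabla\omega_a}_\infty\lesssim\eps$ on $[0,T]$, and
\[
\int_0^T\Gamma\,dt\lesssim1,\qquad \norm{\omega_a(T)-\theta^\flat(T)}+\int_0^T\norm r\,dt\lesssim\eps\nu^{1/2}.
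\]
\end{prop}

\begin{proof}
Throughout, $0\le t\le T$, so that $\log(2+\tau)\lesssim L$. Let $F_k$ be as in \eqref{scale} for $f^\flat$. Only $|k|\le2\Lambda$ occur. Since $s-1>\beta$, the Cauchy--Schwarz inequality gives
\begin{gather*}
\sum_k\norm{\jb y^\beta F_k}_{H^1}\lesssim\sum_k|k|^{\beta-\frac12}\norm{\jb y^\beta(k,\de_y)f^\flat_k}\lesssim a,\\
\sum_k|k|\norm{F_k}_{H^1}\lesssim L^{1/2}\norm{f^\flat}_{H^2}\lesssim D .
\end{gather*}
Proposition \ref{prop lin} and \eqref{scale} therefore yield
\begin{gather}
\norm\varphi_\infty\lesssim a,\qquad \norm{\de_x\varphi}_\infty\lesssim D,\qquad \norm{y\de_x\varphi}_\infty\lesssim a\rho(\tau),\label{a1}\\
\norm{Z\varphi}+\jb\tau^{2/3}\norm{|\de_x|^{4/3}\varphi}+\tau^{1/2}\norm{y\de_x^2\varphi}+\tau\norm{y^2\de_x^2\varphi}\lesssim a,\label{a2}\\
\norm{\de_x^2\varphi}+\norm{Z^2\varphi}+\jb t\norm{Z\chi}+t^2\norm{\de_x^2\chi}\lesssim D/L .\label{a3}
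\end{gather}
Summing $\norm{Z\varphi_k}_\infty^2\le2\norm{Z\varphi_k}\norm{Z^2\varphi_k}$ over the modes, we also get
\begin{equation}\label{a4}
\norm{Z\varphi}_\infty\lesssim(\Lambda aD)^{1/2},\qquad \norm{\de_x\chi}\lesssim\min\{a,DL^{-1}t^{-2}\}.
\end{equation}
For the mean part, $\norm{\de_y\theta^\flat}_\infty\lesssim D$ and $\norm{\theta^\flat}_{H^1(\RR)}\lesssim a$. Hence
\[
\norm{\Phi_y}_\infty+\norm{\Phi_{yy}}_{L^2(\RR)}\lesssim at,\qquad \norm{\Phi_{yy}}_\infty\lesssim t .
\]

Because $\beta>1/3$, we have $\sup_t t\rho(\tau)+\int_0^\infty\rho(\tau)dt\lesssim h^{-1}$. With $B=2ty+\Phi_y$ we have $\de_y\varphi^\sharp=(Z\varphi-B\de_x\varphi)^\sharp$, so
\[
\norm{\nabla\omega_a}_\infty\lesssim D+(\Lambda aD)^{1/2}+at\rho(\tau)+aTD\lesssim\eps .
\]
Similarly, $\int_0^T\Gamma\,dt\lesssim\nu T+a/h+D^2T\lesssim1$. By \eqref{a2}, $\norm{\varphi(T)}\lesssim a(\nu T^3)^{-2/3}=\eps\nu^{1/2}$.

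It remains to bound the residual. Set $m=\Delta^{-1}\varphi^\sharp-\chi^\sharp$. The mean velocity of $\omega_a$ is $\Phi_t$, and the change of variables preserves Jacobians. Thus
\[
r=r_1+\big(\nabla^\perp m\cdot\nabla\omega_a-2\de_xm\big)+\de_y\theta^\flat\,\de_x\chi^\sharp+\big(\de_x\chi\,Z\varphi-Z\chi\,\de_x\varphi\big)^\sharp,
\]
where $r_1=(4\nu t^2\de_x^2\cR\varphi)^\sharp-\nu\Delta\varphi^\sharp$. We show that each term is $O(\eps h^{3/2})$ in $L^1(0,T;L^2)$.

Expanding $(Z-B\de_x)^2$ gives
\[
r_1=-\nu\big(\de_x^2\varphi+Z^2\varphi+8t^2\de_x^2\chi-2B\de_xZ\varphi-B_y\de_x\varphi+(4ty\Phi_y+\Phi_y^2)\de_x^2\varphi\big)^\sharp .
\]
We have $\norm{\de_xZ\varphi}\lesssim\Lambda a\le1$. An integration by parts gives
\[
\norm{y\de_xZ\varphi}^2\le\norm{y^2\de_x^2\varphi}\norm{Z^2\varphi}+2\norm{\de_x\varphi}\norm{y\de_xZ\varphi},
\]
so $\norm{y\de_xZ\varphi}\lesssim a+(aD/\tau)^{1/2}$. Therefore
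\[
\norm{r_1}\lesssim\nu\big(D+at+t(aD/\tau)^{1/2}+a^2t^2\tau^{-1/2}+a^2t^2D\big).
\]
The integrals of these five terms over $[0,T]$ are at most $C\eps$ times $h^{5/2}$, $h^{3/2}$, $h^{7/4}$, $h^{13/8}$ and $h^2$, respectively.

Next, $\varphi^\sharp=\de_x^2\chi^\sharp+(\de_y+\Phi_y\de_x)^2\chi^\sharp$, and so
\[
\Delta m=2\de_y(\Phi_y\de_x\chi^\sharp)-\Phi_{yy}\de_x\chi^\sharp+\Phi_y^2\de_x^2\chi^\sharp .
\]
On nonzero modes, $\nabla\Delta^{-1}$ maps $L^1_y$ to $L^2_y$ uniformly in $k$. Using this for the middle term, we get $\norm{\nabla m}\lesssim(at+a^2t^2)\norm{\de_x\chi}$. By \eqref{a4},
\[
\int_0^T\norm{\nabla m}\,dt\lesssim aD+a^2DT\lesssim\eps h^{3/2}.
\]

Finally, $\int_0^T\norm{\de_x\chi}dt\lesssim(aD)^{1/2}$ and $\int_0^T\norm{Z\chi}dt\lesssim D$. The last two terms of $r$ thus contribute at most $C(D^2+\Lambda^{1/2}aD)\lesssim\eps h^{3/2}$.
\end{proof}

\section{Relative Entropy Estimates}
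In this section, $\omega_a$ is any smooth, rapidly decaying function with $|\de_y\omega_a|\le1$, and $r$ is its residual \eqref{res}. Put
\[
Y=y-\omega/2,\quad Y_a=y-\omega_a/2,\quad U_a=(y^2,0)+u_a,\quad e=\omega-\omega_a,\quad v=u-u_a .
\]
Then
\[
\de_tY+U\cdot\nabla Y=\nu\Delta Y,\qquad \de_tY_a+U_a\cdot\nabla Y_a=\nu\Delta Y_a-r/2 .
\]
Since $\frac12\le\de_yY_a\le\frac32$, we can define the displacement $w$ by
\[
Y_a(t,x,\sigma)=Y(t,x,y),\qquad \sigma=y+w(t,x,y).
\]
It satisfies $|w|\le|e|\le3|w|$. No monotonicity is required of $Y$. The relative entropy is
\[
\cE=\int\!\!\int_y^\sigma\big(Y(x,y)-Y_a(x,y')\big)\,dy',\qquad \tfrac14\norm w^2\le\cE\le\tfrac34\norm w^2 .
\]

\begin{lemma}\label{lem id}
On a strip of any period,
\begin{multline}\label{id}
\cE'+\nu\int\de_yY_a(x,\sigma)|\nabla w|^2\\
=\int\!\!\int_y^\sigma\Big\{\big[U_a(x,y')-U_a(x,y)\big]\cdot\nabla Y_a(x,y')-v_1(x,y)\de_xY_a(x,y')+\tfrac12r(x,y')\Big\}dy'.
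\end{multline}
In particular, if $\omega_a=\theta(t,y)$ solves the heat equation and $|\de_y\theta|\le1$, then
\begin{equation}\label{mono}
\norm{e(t)}^2+\nu\int_{t_0}^t\norm{\nabla w}^2dt'\lesssim\norm{e(t_0)}^2\qquad(t\ge t_0).
\end{equation}
\end{lemma}

\begin{proof}
We have $\cE'=\int w\,\de_tY-\int\!\int_y^\sigma\de_tY_a\,dy'$. The gradient of the density of $\cE$ is $w\nabla Y-\int_y^\sigma\nabla Y_a\,dy'$. Since $U$ is divergence free,
\[
\int w\,U\cdot\nabla Y=\int U(x,y)\cdot\int_y^\sigma\nabla Y_a\,dy'.
\]
Write $U=U_a+v$ and note that
\[
\int v_2\int_y^\sigma\de_yY_a\,dy'=-\tfrac12\int v_2e=0 .
\]
This gives the right-hand side of \eqref{id}.

For the viscous terms we use
\begin{gather*}
\nabla Y=(\nabla Y_a)(x,\sigma)+\de_yY_a(x,\sigma)\nabla w,\\
\nabla\cdot\int_y^\sigma\nabla Y_a\,dy'=\int_y^\sigma\Delta Y_a\,dy'+\nabla w\cdot(\nabla Y_a)(x,\sigma).
\end{gather*}
They give $\int w\Delta Y-\int\!\int_y^\sigma\Delta Y_a\,dy'=-\int\de_yY_a(x,\sigma)|\nabla w|^2$, which proves \eqref{id}. If $\omega_a$ is a shear solving the heat equation, the right-hand side vanishes.
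\end{proof}

We collect some bounds, which hold uniformly for periods at least $2\pi$. Define $\zeta$ by
\[
\jb{\zeta,G}=\int\!\!\int_y^\sigma G(x,y')\,dy'.
\]
The Hardy--Littlewood maximal inequality in $y$ and Taylor's formula give
\begin{equation}\label{zeta}
\int\Big|\int_y^\sigma|G|\,dy'\Big|\lesssim\norm G\norm w,\qquad \norm\zeta\lesssim\norm w,\qquad |\jb{\zeta-w,G}|\le\tfrac12\norm{\de_yG}_\infty\norm w^2 .
\end{equation}
Let $b(x)=v_1(x,0)$, which has zero mean. Since $\norm{\nabla v}=\norm e$, the trace inequality and Hardy's inequality give
\begin{equation}\label{trace}
\norm b_{\dot H^{1/2}}+\norm{(v_1-b)/y}\lesssim\norm w .
\end{equation}
For $y'$ between $y$ and $\sigma$ we have $|y|\le|y'|+|w|$ and $|y'^2-y^2|\le|w|(2|y'|+|w|)$. Also $\norm w_4^2\lesssim\norm w\norm w_{H^1}$. Hence
\begin{equation}\label{cubic}
\int\Big|\int_y^\sigma(y'^2-y^2)G\,dy'\Big|+\int\Big|(v_1-b)\int_y^\sigma G\,dy'\Big|
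\lesssim\big(\norm{yG}_\infty+\norm G_\infty\norm w_{H^1}\big)\norm w^2 .
\end{equation}

\begin{prop}\label{prop stab}
On $\TT\times\RR$, let $|\de_y\omega_a|\le1$ on $[0,T]$ and $\int_0^T\Gamma\,dt\le K$, with $\Gamma$ as in \eqref{Gamma}. There are $c_K,C_K>0$ such that, if
\[
\delta:=\norm{e(0)}+\int_0^T\norm r\,dt\le c_K\nu^{1/2},
\]
then $\norm e\le C_K\delta$ on $[0,T]$.
\end{prop}

\begin{proof}
We estimate the right-hand side of \eqref{id}. The terms containing $y'^2-y^2$ and $v_1-b$ are bounded by \eqref{cubic} with $G=\de_x\omega_a$. By the Sobolev embedding in $x$, the term containing $b$ satisfies
\[
|\jb{\zeta,b\,\de_x\omega_a}|\lesssim\norm w\norm b_{L^4}\norm{\de_x\omega_a}_{L^4_xL^2_y}\lesssim N\norm w^2 .
\]
Next, $\norm{\nabla u_{a,2}}_\infty\lesssim\sum_k|k|^{1/2}\norm{\omega_{a,k}}\lesssim N$ and $\de_yu_{a,1}=\de_xu_{a,2}-\omega_a$. So the increment of $u_a$ contributes at most
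\[
C\big(N+(N+\norm{\omega_a}_\infty)\norm{\de_x\omega_a}_\infty\big)\norm w^2 .
\]
By \eqref{zeta}, the residual contributes at most $C\norm r\norm w$.

As long as $\norm w^2\le\nu$, Young's inequality gives
\[
C\norm{\de_x\omega_a}_\infty\norm w_{H^1}\norm w^2\le\tfrac\nu2\norm{\nabla w}^2+C'\big(\nu+\norm{\de_x\omega_a}_\infty^2\big)\norm w^2 .
\]
Thus $\cE'\lesssim\Gamma\cE+\norm r\cE^{1/2}$. We conclude by Gr\"onwall's inequality and continuity.
\end{proof}

\section{Enhanced Dissipation Near a Shear Flow}
We now work at the length scale $\lambda=\nu^{1/4}$. In this section, $0<\lambda\le1$, and $\omega$ solves \eqref{NS} with viscosity $\lambda$ on $(\RR/2\pi\lambda^{-1}\ZZ)\times\RR$. The $x$-frequencies therefore belong to $\lambda\ZZ$. All constants are independent of $\lambda$. For a Schwartz function $\theta(y)$ set
\[
[\theta]=\norm\theta_\infty+\lambda^{-1/2}\norm{\theta'}_{H^2(\RR)} .
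\]
This quantity does not increase along the heat flow.

\begin{prop}\label{prop dec}
There are $\eps_1,c>0$ such that, if $\delta=\norm{\omega(0)-\theta_0}$ and $[\theta_0]+\delta\le\eps_1$, then $\norm{\PP_{\neq}\omega(t)}\lesssim e^{-c\lambda t}\delta$ for all $t\ge0$.
\end{prop}

It follows by iterating the next lemma.

\begin{lemma}\label{lem step}
There are $\eps_2,K,C>0$ with the following property. If $\delta=\norm{\omega(0)-\theta_0}$ and $[\theta_0]+\delta\le\eps_2$, then there are $t_1\in[0,K/\lambda]$ and a Schwartz function $\theta_1(y)$ with
\[
[\theta_1]\le[\theta_0]+C\delta,\qquad \norm{\omega(t_1)-\theta_1}\le\delta/2 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop dec}]
If $\eps_1$ is small, the lemma can be applied repeatedly. It gives times $t_n\le nK/\lambda$ and shears $\theta_n$ with $[\theta_n]\le[\theta_0]+2C\delta$ and $\norm{\omega(t_n)-\theta_n}\le2^{-n}\delta$. By \eqref{mono}, $\norm{\PP_{\neq}\omega(t)}\lesssim2^{-n}\delta$ for all $t\ge t_n$.
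\end{proof}

The lemma rests on a virial estimate. Let $A=y\de_y+\frac12$ and, on nonzero modes,
\[
S=(1+\cR)^{-1/2},\qquad M=\kappa SAS\kappa .
\]
We set $M=0$ on the zero mode. The operator $M$ is skew-adjoint and commutes with $\de_x$. The positive commutator \eqref{vir} below is the one behind the hypocoercive functionals of \cite{CZEW,DZ} and the dilation multiplier of \cite{Zh}.

\begin{lemma}\label{lem M}
Let $\zeta$ be bounded and rapidly decaying, and let $\xi=M\zeta$. Then
\begin{gather}
\norm{\jb y\xi}+\norm{|\nabla|^{-1}\xi}\lesssim\norm\zeta,\label{M1}\\
\jb{\zeta,\cR\xi}\le-\tfrac19\norm{\kappa\PP_{\neq}\zeta}^2+C\norm{\Pi\zeta}\norm\zeta,\label{M2}\\
|\jb{\zeta,b\xi}|\lesssim\norm b_{\dot H^{1/2}}\norm\zeta^2\quad\text{for real }b=b(x),\label{M3}
\end{gather}
where $\Pi$ is the projection onto the frequencies $1\le|(k,\eta)|\le2$.
\end{lemma}

\begin{proof}
Since $\cR=y^2+2|\nabla|^{-2}$, the operators $S$, $yS$ and $|\nabla|^{-1}S$ have norm at most $1$. Write
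\[
S=\frac2\pi\int_0^\infty S_p\,dp,\qquad S_p=(1+p^2+\cR)^{-1}.
\]
We have $[\de_y,S_p]=-2S_pyS_p$ and $\norm{yS_py}\le1$, so $\norm{y[\de_y,S]}\le2$. Hence $AS\kappa$ is bounded on $L^2$. With $F=S\kappa\PP_{\neq}\zeta$, we obtain $\norm{AF}\lesssim\norm\zeta$. Since $\xi=\kappa SAF$, this gives \eqref{M1}.

Let $\Psi=\Delta^{-1}F$. Integration by parts gives $2\jb{yF,\Psi_y}=\norm{\Psi_x}^2-\norm{\Psi_y}^2$, and then
\begin{equation}\label{vir}
\jb{\cR F,AF}=-\norm{yF}^2-2\norm{\Psi_y}^2 .
\end{equation}
The first identity also gives $\norm{\Psi_x}^2\le\norm{yF}^2+2\norm{\Psi_y}^2$. Therefore
\[
-3\jb{\cR F,AF}\ge\norm{yF}^2+2\norm{\nabla\Psi}^2=\jb{\cR F,F}\ge\tfrac13\norm{\kappa\PP_{\neq}\zeta}^2 .
\]
In the last step we used $\cR S^2=1-S^2\ge2(2+|\nabla|^2)^{-1}$ and the support of $\kappa$. Now
\[
\jb{\zeta,\cR\xi}=\jb{\cR F,AF}+\jb{\zeta,[y^2,\kappa]SAF}.
\]
We can write $[y^2,\kappa]=\kappa'y+\kappa''$, where $\kappa',\kappa''$ are bounded multipliers supported in $1\le|(k,\eta)|\le2$. This proves \eqref{M2}.

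For \eqref{M3}, let $M_k$ be the action of $M$ on the mode $k$, regarded as a function of real $k\ne0$. We have $0\le-k\de_k\cR\le2\cR$, so $\norm{k\de_kS_p}\le2(1+p^2)^{-1}$ and $\norm{k\de_kS}\le2$. Moreover, $\de_kM_k=X-X^*$ with $X=\de_k(\kappa S)AS\kappa$. Hence $\norm{M_k}+\norm{k\de_kM_k}\lesssim1$, and consequently
\[
\norm{M_k-M_l}\lesssim\frac{|k-l|}{|k|+|l|}\qquad(k\ne l).
\]
By skew-adjointness, $\jb{\zeta,b\xi}=\frac12\jb{\zeta,[b,M]\zeta}$. The Cauchy--Schwarz inequality gives
\[
\norm{[b,M]}^2\le\sum_{k,l\in\lambda\ZZ}|b_{k-l}|^2\norm{M_k-M_l}^2\lesssim\lambda^{-1}\sum_{j\in\lambda\ZZ}|j||b_j|^2\lesssim\norm b_{\dot H^{1/2}}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem step}]
We use the notation of Section 4 with $\omega_a=\theta=e^{\lambda t\de_y^2}\theta_0$, and write $\Theta=y-\theta/2$. By \eqref{mono},
\begin{equation}\label{basic}
\norm w\lesssim\delta\le\eps_2,\qquad \lambda\int_0^\infty\norm{\nabla w}^2dt\lesssim\delta^2 .
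\end{equation}
From $Y=\Theta(t,\sigma)$ we obtain
\begin{gather}
e=-2w+\int_y^\sigma\theta'\,dy',\label{ew}\\
\de_t\sigma+U\cdot\nabla\sigma=\lambda\Delta\sigma+\lambda q\,(2w_y+|\nabla w|^2),\notag
\end{gather}
where $q=(\Theta''/\Theta')(t,\sigma)$ is bounded.

Let $\phi$ be a fixed test function with $\PP_0\phi=0$, and let $\xi=\de_x\phi$. Then $\frac d{dt}\jb{\zeta,\phi}=\int\phi(x,\sigma)\de_t\sigma$. Since $\int U\cdot\nabla\int_y^\sigma\phi\,dy'=0$, we have
\[
-\int\phi(x,\sigma)U\cdot\nabla\sigma=\int U_1\int_y^\sigma\xi\,dy'-\int u_2\phi,\qquad -\int u_2\phi=\jb{e,\Delta^{-1}\xi}.
\]
Write $U_1=y^2+\bar u+v_1$, where $\bar u=-\int_0^y\theta\,dy'$. We arrive at
\begin{equation}\label{weak}
\frac d{dt}\jb{\zeta,\phi}=\jb{\zeta,\cR\xi}+\jb{\zeta,b\xi}+J_1+J_2+J_3+J_4,
\end{equation}
where
\begin{align*}
J_1&=\int\!\!\int_y^\sigma(y^2-y'^2)\xi\,dy'+\int(v_1-b)\int_y^\sigma\xi\,dy',\\
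J_2&=\int\bar u\int_y^\sigma\xi\,dy',\qquad\quad J_3=\jb{e+2\zeta,\Delta^{-1}\xi},\\
J_4&=\lambda\int\phi(x,\sigma)\big(\Delta\sigma+q(2w_y+|\nabla w|^2)\big).
\end{align*}

Consider $\mathcal V=\jb{\zeta,\de_x^{-1}M\zeta}$, which satisfies $|\mathcal V|\lesssim\lambda^{-1}\delta^2$. The operator $\de_x^{-1}M$ is symmetric, so $\frac12\mathcal V'$ is the right-hand side of \eqref{weak} with $\xi=M\zeta$. This $\xi$ has frequencies at most $2$. By \eqref{M1} and Bernstein's inequality, the $L^2$ and $L^\infty$ norms of
\[
\xi,\qquad y\xi,\qquad \nabla\Delta^{-1}\xi,\qquad \lambda\phi,
\]
and of their derivatives are all $O(\norm w)$. We estimate the terms in \eqref{weak} in turn.

By \eqref{M3}, \eqref{trace} and \eqref{cubic},
\[
|\jb{\zeta,b\xi}|+|J_1|\lesssim\eps_2\norm w_{H^1}^2 .
\]
Since $|\bar u(y)|\le\eps_2(|y'|+|w|)$, \eqref{zeta} gives $|J_2|\lesssim\eps_2\norm w^2$.

By \eqref{ew}, $e+2\zeta=2(\zeta-w)+\int_y^\sigma\theta'dy'$. We use \eqref{zeta} for the first term and the maximal inequality for the second:
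\[
|J_3|\lesssim\norm w^3+\norm w\norm{\theta'}_{L^2(\RR)}\norm{\Delta^{-1}\xi}_{L^\infty_yL^2_x}\lesssim\eps_2\norm w^2 .
\]
Here $\norm{\Delta^{-1}\xi}_{L^\infty_yL^2_x}\lesssim\lambda^{-1/2}\norm{\nabla\Delta^{-1}\xi}$, because $|k|\ge\lambda$.

For $J_4$, note that $\int\phi_y(x,\sigma)\sigma_y=0$. Hence
\[
\int\phi(x,\sigma)\Delta\sigma=-\int\xi(x,\sigma)w_x-\int\phi_y(x,\sigma)(w_y+|\nabla w|^2).
\]
For any $G$ we have $\norm{G(x,\sigma)}\le\norm G+\norm{G_y}_\infty\norm w$. It follows that
\[
|J_4|\lesssim\norm w\norm{\nabla w}+\norm{\nabla w}^2 .
\]

Finally, \eqref{zeta} and Bernstein's inequality give $\norm{\Pi(\zeta-w)}+\norm{\kappa(\zeta-w)}\lesssim\norm w^2$. Thus
\[
\norm{\Pi\zeta}\lesssim\norm{\nabla w}+\norm w^2,\qquad \norm{\PP_{\neq}w}\lesssim\norm{\kappa\PP_{\neq}\zeta}+\norm{\nabla w}+\norm w^2 .
\]
Combining these bounds with \eqref{M2}, we obtain for some $c>0$
\[
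\mathcal V'+c\norm{\PP_{\neq}w}^2\le C\big(\norm w\norm{\nabla w}+\norm{\nabla w}^2+\eps_2\norm w^2\big).
\]

Average this inequality over $[0,K/\lambda]$, with $K\ge1$, and use \eqref{basic}. We find a time $t_1$ in this interval at which
\[
\norm{\PP_{\neq}w}^2+\norm{\nabla w}^2\lesssim(K^{-1/2}+\eps_2)\delta^2 .
\]
Set $\theta_1=\theta(t_1)-2\kappa\PP_0w(t_1)$. Since $\norm{\kappa\PP_0w}_{H^3(\RR)}\lesssim\lambda^{1/2}\norm w$, we have $[\theta_1]\le[\theta_0]+C\delta$. By \eqref{ew},
\[
\norm{\omega(t_1)-\theta_1}\lesssim\norm{\PP_{\neq}w}+\norm{\nabla w}+\eps_2\norm w .
\]
This is at most $\delta/2$ if $K$ is large and $\eps_2$ is small.
\end{proof}

\section{Nonlinear Transition Threshold}
\begin{proof}[Proof of Theorems \ref{thm main} and \ref{thm sum}]
Let $\theta=e^{\nu t\de_y^2}\PP_0f$ and
\[
\delta=\norm{\omega_{in}-\PP_0f}\le\norm{\PP_{\neq}\omega_{in}}+\norm{\PP_0g}.
\]
We prove two bounds for $e=\omega-\theta$, whose velocity we denote by $v$.

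First, $e$ solves $\de_te+U\cdot\nabla e-2v_2+v_2\theta'=\nu\Delta e$. Hence
\begin{equation}\label{crude}
\frac12\frac d{dt}\norm e^2\le\norm{\theta'}_{L^2(\RR)}\norm{v_2}_{L^\infty_yL^2_x}\norm e\lesssim\norm{\theta'}_{L^2(\RR)}\norm e^2 .
\end{equation}
This gives $\norm e\lesssim\delta$ on $[0,1]$. For $t\ge1$, the heat flow gives $\norm{\theta'}_\infty\lesssim\eps_0\nu^{\frac13-\frac14}$, so \eqref{mono} applies if $\eps_0$ is small. Thus
\begin{equation}\label{b1}
\norm{e(t)}\lesssim\delta\qquad\text{for all }t\ge0 .
\end{equation}

Second, let $\omega_a$ be the approximate solution of Section 3, with $\eps=\eps_0$. By \eqref{cut}, $\norm{\omega_{in}-\omega_a(0)}\lesssim\eps_0\nu^{1/2}$. For small $\eps_0$, Propositions \ref{prop app} and \ref{prop stab} give $\norm{\omega(T)-\theta^\flat(T)}\lesssim\eps_0\nu^{1/2}$. We also have $\norm{\theta-\theta^\flat}\lesssim\eps_0\nu^{1/2}$. Since $1\le T\le t_0:=\nu^{-1/2}$, \eqref{mono} yields
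\begin{equation}\label{b2}
\norm{e(t_0)}\lesssim\eps_0\nu^{1/2}.
\end{equation}

Now let $\lambda=\nu^{1/4}$ and
\[
\omega^\lambda(t,x,y)=\lambda^{-1}\omega(t_0+t/\lambda,\lambda x,\lambda y),\qquad \theta_0(y)=\lambda^{-1}\theta(t_0,\lambda y).
\]
Then $\omega^\lambda$ solves the problem of Section 5, and by \eqref{b2}
\[
\norm{\omega^\lambda(0)-\theta_0}=\lambda^{-2}\norm{e(t_0)}\lesssim\eps_0 .
\]
Since $\nu t_0=\lambda^2$, the function $\theta_0$ is the image of $\lambda^{-1}\PP_0f(\lambda\,\cdot)$ under $e^{\de_y^2}$. Hence $[\theta_0]\lesssim\lambda^{-1}\norm f_{H^1}\lesssim\eps_0$. Proposition \ref{prop dec} and \eqref{b1} give
\[
\norm{\PP_{\neq}\omega(t)}\lesssim e^{-c\nu^{1/2}(t-t_0)}\norm{e(t_0)}\lesssim e^{-c\nu^{1/2}t}\delta\qquad(t\ge t_0).
\]
For $t\le t_0$ the same bound follows from \eqref{b1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $s'>4/3$ with $\gamma-(s'-s)/8\ge1/3$. Let $\Lambda=\nu^{-1/8}$, $f=\kappa_\Lambda\omega_{in}$ and $g=\omega_{in}-f$. Then
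\[
\norm{\jb y^\beta f}_{H^{s'}}\lesssim\eps_0\nu^\gamma\Lambda^{s'-s}\le\eps_0\nu^{1/3},\qquad \norm g\lesssim\eps_0\nu^\gamma\Lambda^{-s}\le\eps_0\nu^{1/2}.
\]
Since $\norm g\le\norm{\omega_{in}}$, Theorem \ref{thm sum} gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop low}]
If $\omega$ is a Schwartz solution with viscosity $\mu$ and $n\ge1$ is an integer, then $n^{-1}\omega(t/n,nx,ny)$ is a solution with viscosity $\nu=\mu n^{-3}$. Its initial weighted $H^s$ norm is $O(n^{s-3/2})=O(\nu^{\frac12-\frac s3})$. So it suffices to find one viscosity and one Schwartz datum for which $\norm{\PP_{\neq}\omega}$ grows by a factor larger than $C_1$. Suppose that there is none.

Let $\theta_0=j^{-1}\sin(j^2y)e^{-y^2}$, with $j\ge1$, and $W=y^2-\int_0^y\theta_0$. Let $\varphi_0=\Delta_1\Psi_0$, where $\Psi_0\in C_c^\infty(\RR)$ equals $1$ on $[-1,1]$. Consider the solution with viscosity $\mu$ and datum $\theta_0+\mu\operatorname{Re}(e^{ix}\varphi_0)$.

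By \eqref{crude}, $\mu^{-1}(\omega-e^{\mu t\de_y^2}\theta_0)$ stays bounded in $L^\infty(0,1;L^2)$ as $\mu\to0$. The quadratic and viscous terms in its equation tend to zero in distributions. The first Fourier mode of a weak limit thus gives a weak solution of
\[
\de_t\varphi+iW\varphi=iW''\Psi,\qquad \Delta_1\Psi=\varphi,\qquad \varphi(0)=\varphi_0,
\]
which by our assumption satisfies $\norm{\varphi(t)}\le C_1\norm{\varphi_0}$.

The equation can be written as
\[
i\de_t\Psi=\Delta_1^{-1}\big((W\Psi'-W'\Psi)'-W\Psi\big).
\]
We have $|W|+|W'|\lesssim\jb y^2$ uniformly in $j$, and $\Delta_1^{-1}$ has kernel $-\frac12e^{-|y|}$. Hence $\de_t\Psi$ is bounded on $[-1,1]$ uniformly in $j$. So there is $t_*\in(0,1)$, independent of $j$, such that
\[
\Big|\int_0^{t_*}e^{itW}\Psi\,dt\Big|\ge t_*/2\qquad\text{on }[-1,1].
\]
Duhamel's formula now gives
\[
\norm{\varphi(t_*)}\ge\tfrac12t_*\norm{W''}_{L^2(-1,1)}-\norm{\varphi_0}.
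\]
The right-hand side tends to infinity with $j$, a contradiction.
\end{proof}

\end{document}
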